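\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Oe}{\mathcal{O}_\varepsilon}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[NLS with a resonant potential]{Global dynamics and the failure of soliton resolution for the cubic NLS with a resonant potential}
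\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study radial solutions of the $3d$ focusing cubic nonlinear Schr\"odinger equation with a Schwartz potential $V$ such that $-\Delta+V$ is nonnegative and has a zero resonance, for example $V=-2\sech^2|x|$. In an invariant open region of $H^1$, every solution scatters, stays trapped, or splits into a free wave and a remainder that keeps a fixed amount of mass while its $\dot H^1$-norm tends to zero. The third behavior occurs on every path of data joining the first two. Consequently soliton resolution in $H^1$, and even asymptotic compactness, fail for this equation.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns radial solutions of the focusing cubic nonlinear Schr\"odinger equation (NLS) on $\R^3$,
\begin{equation}\label{nls}
\begin{cases}
i\partial_t u = Hu-|u|^2u,\\
u(0)=u_0\in H^1_{\rad}(\R^3),
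\end{cases}
\end{equation}
with $H=-\Delta+V$. The potential is radial and Schwartz, and we take it at the point where a first bound state is about to appear: $H$ is nonnegative and has a resonance at zero energy. A concrete example is $V(x)=-2\sech^2|x|$.

Suppose for a moment that $H$ has one negative eigenvalue and no resonance. Small solutions then split into a nonlinear ground state and radiation \cite{SW,GNT}. Nakanishi \cite{Nakanishi} showed that the same holds for all bounded radial solutions of small mass with energy below the first excited soliton, and Masaki, Murphy and Segata \cite{MMS} removed the radial assumption. These theorems verify special cases of the soliton resolution conjecture. For radial solutions that stay bounded in $H^1$, the conjecture predicts
\begin{equation}\label{resolution}
u(t)=e^{it\Delta}u_++e^{i\theta(t)}Q+o_{H^1}(1)\qtq{as}t\to\infty,
\end{equation}
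where $Q$ is zero or the profile of a standing wave. A weaker prediction, \emph{asymptotic compactness}, is that $u(t)-e^{it\Delta}u_+$ is precompact in $H^1$.

Tao proved asymptotic compactness in dimensions $d\ge5$ for mass-supercritical, energy-subcritical nonlinearities \cite{Tao07}. For radial solutions he allowed a potential in $C_c^\infty$ with no spectral assumption \cite{Tao08}. For the $3d$ cubic equation with $V=0$, he obtained a radial decomposition with an error that is small only in $\dot H^1$, and he pointed out that he could not prevent very low frequencies from absorbing a definite amount of mass \cite{Tao04}. For general localized interactions in three dimensions, Liu and Soffer \cite{LS} decomposed bounded radial solutions into a free wave and a \emph{weakly localized} part, which is allowed to spread slowly; see also \cite{Soffer}. To our knowledge it has been open whether such spreading really takes place for an autonomous equation like \eqref{nls}. We show that it does.

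The statement requires some notation. We set
\[
\M(u)=\tfrac1{4\pi}\int|u|^2\,dx,\quad \HH(u)=\tfrac1{4\pi}\int|\nabla u|^2+V|u|^2\,dx,\quad \G(u)=\tfrac1{4\pi}\int|u|^4\,dx.
\]
The mass $\M$ and the energy $\E=\frac12\HH-\frac14\G$ are conserved. The precise hypotheses on $V$ are given in Section~\ref{S:potential}. They provide a positive solution $\psi(|x|)/|x|$ of $Hu=0$ with $\psi(\infty)=1$, and we define
\[
\gamma=\int_0^\infty\frac{\psi(r)^4}{r^2}\,dr,\qquad M_*=\frac1{2\gamma}.
\]
We work in the open set
\[
\Oe=\bigl\{u_0\in H^1_{\rad}:\ \M(u_0)<M_*+M_*^{3/2}\eps,\ \ \HH(u_0)<\eps^2,\ \ \E(u_0)<\tfrac12M_*^{1/2}\eps^3\bigr\}.
\]

\begin{theorem}\label{T}
Let $V$ satisfy {\rm(A1)} and {\rm(A2)} below, and let $\eps>0$ be sufficiently small. For each $u_0\in\Oe$, the solution $u$ of \eqref{nls} is global and bounded in $H^1$, and $e^{-it\Delta}u(t)$ converges weakly in $H^1$ to some $u_+$ as $t\to\infty$. Write
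\[
u(t)=e^{it\Delta}u_++u_b(t).
\]
Then exactly one of the following holds as $t\to\infty$.
\begin{itemize}
\item[(i)] {\rm Scattering:} $\|u_b(t)\|_{H^1}\to0$.
\item[(ii)] {\rm Trapping:} $\E(u_b(t))$ has a negative limit, and $\liminf\|u(t)\|_{L^2(|x|\le R)}>0$ for some $R$.
\item[(iii)] {\rm Spreading:} there is $m\ge m_0(V)>0$ such that
\[
\|\nabla u_b(t)\|_{L^2}\to0\qtq{and}\M(u_b(t))\to m.
\]
Moreover, for all $R,\alpha>0$, the mass of $u_b(t)$ in $\{|x|\le R\}\cup\{|x|\ge\alpha t\}$ tends to zero.
\end{itemize}
The data leading to {\rm(i)} and to {\rm(ii)} form two nonempty open sets. Every continuous path in $\Oe$ from one to the other contains data leading to {\rm(iii)}. In particular, {\rm(iii)} occurs for some real-valued $u_0\in C_c^\infty(\R^3)$.
\end{theorem}

\begin{corollary}\label{C}
Let $u$ be as in {\rm(iii)}. Then $u(t)\to0$ in $L^4$, but there is no $v\in H^1$ for which $\{u(t)-e^{it\Delta}v:t\ge0\}$ is precompact in $L^2$. Thus both \eqref{resolution} and asymptotic compactness fail for \eqref{nls}.
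\end{corollary}

The compactness theorem of \cite{Tao08} therefore has no analogue for the focusing cubic equation in three dimensions, and the weakly localized part in \cite{LS} need not be localized.

Spreading states were previously constructed by Soffer and Wu \cite{SWu} using a time-dependent potential whose width is prescribed to grow. They also occur when the nonlinearity is itself mass-critical at small amplitude. Examples are pseudoconformal images of blow-up solutions of the mass-critical NLS, and Lan's `blow-down' solutions of a saturated critical gKdV equation \cite{Lan}. In \eqref{nls} the potential is fixed and the nonlinearity is mass-supercritical. A different failure of resolution, in which a compact profile drifts, was recently found for the energy-critical wave equation \cite{CHS}.

We next describe the mechanism and the proof. Write $u=\psi(r)f(t,r)/r$ with $r=|x|$. At large scales $f$ formally solves the free equation on the half-line with the boundary condition $f_r=-\gamma|f|^2f$ at $r=0$. This point model is mass-critical (cf.\ \cite{ADFT,HL}). Its solitons $Ae^{-\kappa r}$ all have mass $M_*$ and energy zero. The cubic term in \eqref{nls} is not exactly concentrated at a point, and its tail weakens the attraction by a relative amount of order $\kappa\log(1/\kappa)$. This logarithm dominates every other correction. It first gives an energy barrier, which makes $\Oe$ invariant.

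The existence of spreading solutions then comes from a shooting argument. Scattering is an open condition. The limit of $\E(u_b(t))$ is upper semicontinuous in the data, so its negativity is an open condition too. Without a resonance, the two sets could be separated by solutions converging to an unstable soliton of positive energy. Our key result, Proposition~\ref{p:key}, says that here no limiting state of nonnegative energy is available except zero. A solution that lies in neither set must therefore tend to zero in $L^4$ without scattering.

The proof of Proposition~\ref{p:key} uses a virial identity adapted to $\psi$. Its terms have no sign at a fixed time. After integration in time, however, the logarithm appears again with a favorable sign. To see this we treat $r$ as the evolution variable and take the Fourier transform in $t$.

We do not determine $m$ or the rate of spreading. The formal picture suggests that $m=M_*$ and that $u_b(t)$ resembles a soliton of the point model with $\kappa(t)\to0$, but we do not prove this. We also make no claim about nonresonant potentials or $V=0$. For standing waves that bifurcate from resonances, see \cite{TW}.

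The sections are arranged as follows.
\begin{itemize}
\item Section~\ref{S:energy} contains the variational estimates.
\item Section~\ref{S:dynamics} proves Theorem~\ref{T} and Corollary~\ref{C}, assuming three propositions.
\item Section~\ref{S:stability} proves the first of these, the stability of scattering.
\item Section~\ref{S:decay} proves the second, a decay estimate for $\nabla u_b$.
\item Section~\ref{S:key} proves the third, Proposition~\ref{p:key}.
\end{itemize}

\subsection{Notation and preliminaries}
Implicit constants depend only on $V$, unless a subscript indicates otherwise. We fix a smooth nonincreasing function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and we set $\chi_R(r)=\chi(r/R)$. Primes denote derivatives in $r$, except on functions of $t$ alone.

We identify a radial function $u$ with the odd function $w(r)=ru(|r|)$ on $\R$. This identifies $H^1_{\rad}(\R^3)$ with the odd part of $H^1(\R)$, $e^{it\Delta}$ with $e^{it\partial_r^2}$, and $H$ with $-\partial_r^2+V(r)$. Equation \eqref{nls} becomes
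\begin{equation}\label{weq}
i\partial_tw=Hw-N(w),\qquad N(w)=r^{-2}|w|^2w.
\end{equation}
Integrals and norms in $r$ are over $(0,\infty)$ unless stated otherwise. Thus $\M=\int|w|^2$, $\HH=\int|w'|^2+V|w|^2$ and $\G=\int r^{-2}|w|^4$.

We use the compactness of $H^1_{\rad}\subset L^4(\R^3)$ and the following standard facts; see \cite{Cazenave,CS}.
\begin{itemize}
\item[(L1)] Equation \eqref{nls} is locally well-posed in $H^1$, and a solution continues as long as its $H^1$-norm stays bounded.
\item[(L2)] On a unit time interval, the Strichartz estimates bound $u$ in $L^{8/3}_tL^\infty_x$, and hence $Vu-|u|^2u$ in $L^1_tH^1_x$, in terms of $\|u\|_{L^\infty_tH^1_x}$. By local smoothing and the $1d$ Strichartz estimate, $w$ is then bounded in $L^2_tH^{3/2}_{\loc}(\R)$ and in $L^4_tW^{1,\infty}(\R)$.
\item[(L3)] A sequence of global solutions that is bounded in $L^\infty_tH^1$ has a subsequence converging to a global solution. The convergence is weak in $H^1$ at each time and, by (L2), strong in $L^2_{\loc}(\R;H^1_{\loc}(\R))$.
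\end{itemize}

\subsection{Assumptions on the external potential}\label{S:potential}
We assume:
\begin{itemize}
\item[(A1)] $V$ is a real, radial Schwartz function on $\R^3$.
\item[(A2)] The equation $-\psi''+V\psi=0$ has a bounded solution with $\psi(0)=0$ and $\psi>0$ on $(0,\infty)$.
\end{itemize}
Then $\psi$ has a positive limit at infinity, which we normalize to be $1$. The function $\psi-1$ and its derivatives decay rapidly, and $\psi(r)\sim\min(r,1)$. Throughout the paper we write
\[
w=\psi f,\qquad \nu=\psi^4/r^2\sim\min(r^2,r^{-2}).
\]
In these variables
\[
\M=\int\psi^2|f|^2,\qquad \HH=\int\psi^2|f'|^2\ge0,\qquad \G=\int\nu|f|^4,\qquad \gamma=\int\nu,
\]
and \eqref{weq} reads
\begin{equation}\label{feq}
i\psi^2\partial_tf+(\psi^2f')'+\nu|f|^2f=0.
\end{equation}

\begin{remark}
For $V=-2\sech^2r$ we have $\psi=\tanh r$. More generally, let $V_0\le0$ be any nonzero radial Schwartz function, possibly of compact support. Then (A2) holds for $V=\theta V_0$, where $\theta$ is the largest number with $-\Delta+\theta V_0\ge0$.
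\end{remark}

\section{The energy near the resonance}\label{S:energy}

We begin with a Gagliardo--Nirenberg inequality that captures the first correction to the point model.

\begin{lemma}\label{L:GN}
There is $\kappa_0\in(0,\gamma)$ such that for $0<\kappa\le\kappa_0$ and all odd $w\in H^1$,
\begin{equation}\label{GN}
\G(w)\le(\gamma-\kappa)\,\kappa^{-2}\bigl(\HH(w)+\kappa^2\M(w)\bigr)^2.
\end{equation}
Moreover,
\begin{equation}\label{sup}
\|w\|_{L^\infty}^2\lesssim\M(w)^{1/2}\,\HH(w)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $0<\kappa\le1$ and $K=\int\psi^2(|f'|^2+\kappa^2|f|^2)$. Given $r>0$, let $K_-$ and $K_+$ be the contributions of $(0,r)$ and $(r,\infty)$ to $K$. Apply Cauchy--Schwarz to
\[
f(r)=\int_r^\infty e^{-\kappa(\rho-r)}\bigl(\kappa f-f'\bigr)(\rho)\,d\rho.
\]
Since $\int_r^\infty|\psi^{-2}-1|\lesssim1+r^{-1}$, we get
\begin{equation}\label{right}
\kappa|f(r)|^2\le2\kappa K_+\int_r^\infty\frac{e^{-2\kappa(\rho-r)}}{\psi(\rho)^2}\,d\rho\le\bigl(1+C\kappa(1+r^{-1})\bigr)K_+.
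\end{equation}
If $2\le r\le1/\kappa$, we also have
\[
|f(r)|^2\lesssim r^{-1}\int_{r/2}^r|f|^2+r\int_{r/2}^r|f'|^2\lesssim\frac{K_-}{\kappa^2r}.
\]
In this range the two bounds combine to give $\kappa|f(r)|^2\le(1+C\kappa)(1-c\kappa r)K$. We square these estimates and integrate against $\nu$:
\[
\kappa^2\G\le K^2\Bigl(\gamma+C\kappa-c\kappa\int_2^{1/\kappa}r\nu\,dr\Bigr).
\]
The last integral is comparable to $\log(1/\kappa)$ for small $\kappa$, and \eqref{GN} follows.

If $\HH\le\M$, then \eqref{sup} follows from \eqref{right} with $\kappa^2=\HH/\M$. If $\HH\ge\M$, it follows from $\|w\|_{L^\infty}^2\le2\|w\|_{L^2}\|w'\|_{L^2}$ and $\|w'\|_{L^2}^2\lesssim\HH+\M$.
\end{proof}

\begin{proposition}[Energy trapping]\label{p:trap}
Let $\eps$ be small. Solutions with data in $\Oe$ are global, remain in $\Oe$, and are uniformly bounded in $H^1$. There is a real-valued radial $\varphi\in C_c^\infty(\R^3)$ with $\E(\varphi)<0$ and $\alpha\varphi\in\Oe$ for all $\alpha\in[0,1]$.
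\end{proposition}

\begin{proof}
Put $\bar M=M_*+M_*^{3/2}\eps$, so that $\gamma\bar M=\frac12+\frac12M_*^{1/2}\eps$. Suppose that $\M(w)\le\bar M$ and $\HH(w)=\eps^2$. Taking $\kappa=\eps\bar M^{-1/2}$ in \eqref{GN} gives $\G\le4\eps^2\bar M(\gamma-\kappa)$. Hence
\[
\E(w)\ge\eps^2\bigl(\tfrac12-\gamma\bar M+\eps\bar M^{1/2}\bigr)\ge\tfrac12M_*^{1/2}\eps^3.
\]
By the conservation laws, a solution starting in $\Oe$ never reaches $\HH=\eps^2$. The first assertion now follows from (L1).

Next fix $\mu\in(M_*,\bar M)$, and take $f=Ae^{-\kappa r}$ with $A>0$ chosen so that $\M=\mu$. As $\kappa\to0$ we have $A^2=2\kappa\mu(1+o(1))$, $\HH=\kappa^2\mu$ and $\G=A^4(\gamma+o(1))$. Thus $\E=\kappa^2\mu(\frac12-\gamma\mu+o(1))$. For small $\kappa$ this function satisfies
\[
\M<\bar M,\qquad\E<0,\qquad\HH<\min(\eps^2,M_*^{1/2}\eps^3).
\]
The same holds for a nearby $\varphi\in C_c^\infty$. Since $\E\le\frac12\HH$, the whole segment $\alpha\varphi$ lies in $\Oe$.
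\end{proof}

We will also need some pointwise bounds.

\begin{lemma}\label{L:pointwise}
Suppose that $\M(w)\le M_*+1$ and that $\HH=\HH(w)$ is small. Then
\begin{gather}
|f(r)-f(1)|\lesssim\HH^{1/2}(r^{1/2}+r^{-1/2}),\qquad|f(r)|\lesssim\HH^{1/4}(1+r^{-1/2}),\label{pw1}\\
|N(w)(r)|\lesssim\HH^{3/4}\min(r^{-1/2},r^{-2}),\label{pw2}\\
\HH\lesssim|\E(w)|+|f(1)|^4.\label{pw3}
\end{gather}
\end{lemma}

\begin{proof}
The first bound in \eqref{pw1} is Cauchy--Schwarz. The second follows from it and \eqref{sup}, and it implies \eqref{pw2}. By \eqref{pw1},
\[
\int\nu|f-f(1)|^4\lesssim\HH^2+\int_1^\infty r^{-2}\min(r^2\HH^2,\HH)\,dr\lesssim\HH^{3/2}.
\]
So $\G\lesssim|f(1)|^4+\HH^{3/2}$, and \eqref{pw3} follows from $\HH=2\E+\frac12\G$.
\end{proof}

\section{Global dynamics}\label{S:dynamics}

From now on $\eps$ is small and $w$ is a solution with data $w_0\in\Oe$. We first separate the radiation from the rest of the solution.

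\begin{lemma}\label{L:radiation}
As $t\to\infty$, $e^{-it\partial_r^2}w(t)$ converges weakly in $H^1$ to some $w_+$. The \emph{bound part} $b(t)=w(t)-e^{it\partial_r^2}w_+$ satisfies
\[
\M(b(t))\to\M_\infty:=\M(w_0)-\|w_+\|_{L^2}^2,\qquad\E(b(t))\to\E_\infty:=\E(w_0)-\tfrac12\|w_+'\|_{L^2}^2.
\]
The function $w_0\mapsto\E_\infty$ is upper semicontinuous on $\Oe$.
\end{lemma}

\begin{proof}
Set $F=Vw-N(w)$, so that $i\partial_tw+w''=F$. By Sobolev embedding on $\R$ and on $\R^3$,
\begin{equation}\label{Fbound}
\|\langle r\rangle^2F(t)\|_{L^2}\lesssim1.
\end{equation}
If $\hat\phi\in C_c^\infty(\R\setminus\{0\})$, non-stationary phase gives $\|\langle r\rangle^{-2}e^{it\partial_r^2}\phi\|_{L^2(\R)}\lesssim_\phi\langle t\rangle^{-2}$. By the Duhamel formula, $(e^{-it\partial_r^2}w(t),\phi)$ then converges as $t\to\infty$, uniformly for $w_0\in\Oe$. Such $\phi$ are dense. Hence $w_+$ exists, and $w_0\mapsto w_+$ is continuous from $\Oe$ to $H^1$ with its weak topology. This gives the semicontinuity.

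We have $e^{-it\partial_r^2}b(t)\rightharpoonup0$, so $b(t)$ is asymptotically orthogonal to the free wave in $L^2$ and in $\dot H^1$. The free wave tends to zero in $L^4(\R^3)$. The two limits follow.
\end{proof}

The proof of Theorem~\ref{T} rests on the next three propositions.

\begin{proposition}[Stability of scattering]\label{p:stability}
There is $\eta_1>0$ with the following property. If $\limsup_{t\to\infty}\|b(t)\|_{H^1}<\eta_1$, then $b(t)\to0$ in $H^1$, and the same holds for all data in a neighborhood of $w_0$.
\end{proposition}

\begin{proposition}[Decay of the bound part]\label{p:decay}
There is $C_0=C_0(V)$ such that for all $R\ge1$,
\[
\limsup_{t\to\infty}\|b'(t)\|_{L^2(R,\infty)}\le C_0R^{-1}.
\]
\end{proposition}

\begin{proposition}[Rigidity]\label{p:key}
Let $\eps$ be sufficiently small. Let $U\in C(\R;H^1)$ be an odd solution of \eqref{weq} such that $\M(U)\le M_*+1$ and, for all $t\in\R$ and $R\ge1$,
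\begin{equation}\label{keyhyp}
\HH(U(t))\le\eps^2,\qquad\|U'(t)\|_{L^2(R,\infty)}\le C_0R^{-1}.
\end{equation}
If $\E(U)\ge0$, then $U\equiv0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T}]
Global existence and the existence of $u_+$ are contained in Proposition~\ref{p:trap} and Lemma~\ref{L:radiation}. We distinguish cases by the sign of $\E_\infty$.

\emph{Step 1: the case $\E_\infty<0$.} Since $\HH\ge0$, we have $\liminf\G(b(t))\ge4|\E_\infty|$, and therefore $\liminf\|u(t)\|_{L^4}>0$. Bounded sets in $H^1_{\rad}$ have uniformly small $L^4$-norm outside a large ball. Inside the ball we interpolate between $L^2$ and $L^6$. This gives (ii).

\emph{Step 2: the case $\E_\infty\ge0$.} Let $t_n\to\infty$. Along a subsequence, $w(t_n+\cdot)$ converges to a global solution $U$ as in (L3). The free wave tends to zero weakly in $H^1$ and strongly in $H^1_{\loc}$, so $b(t_n+\cdot)$ converges to $U$ in the same sense. By Proposition~\ref{p:decay} and weak lower semicontinuity, $U$ satisfies \eqref{keyhyp} and $\M(U)\le M_*+1$.

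Proposition~\ref{p:decay} also upgrades the local convergence of $b'(t_n+\cdot)$ to convergence in $L^2((0,1)\times(0,\infty))$. The remaining terms in the energy converge by the compactness of $H^1_{\rad}\subset L^4$. Thus
\[
\E(U)=\lim_{n\to\infty}\int_0^1\E(b(t_n+t))\,dt=\E_\infty\ge0.
\]
By Proposition~\ref{p:key}, $U\equiv0$, and so $\E_\infty=0$.

As $t_n$ was arbitrary, $b(t)\rightharpoonup0$. Hence $\G(b(t))\to0$ and $\int V|b(t)|^2\to0$. Since $\E(b(t))\to0$, we conclude that
\[
\|b'(t)\|_{L^2}\to0.
\]
If $\M_\infty=0$, we are in case (i). Otherwise Proposition~\ref{p:stability} shows that $m=\M_\infty$ is bounded below by a constant $m_0(V)>0$.

It remains to locate the mass. On $(0,R)$ it is at most $R^2\|b'(t)\|_{L^2}^2\to0$. Since $i\partial_tb+b''=F$, the bound \eqref{Fbound} gives
\[
\Bigl|\frac d{dt}\int(1-\chi_R)|b|^2\Bigr|\lesssim R^{-1}\|b'(t)\|_{L^2}+R^{-2}.
\]
Integrating over $[0,T]$ with $R=\alpha T/2$ shows that $\int_{\alpha T}^\infty|b(T)|^2\to0$ as $T\to\infty$. This gives (iii).

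\emph{Step 3: all three cases occur.} The data leading to (i) form an open set by Proposition~\ref{p:stability}, and this set contains $0$. The data leading to (ii) form the set $\{\E_\infty<0\}$. It is open by Lemma~\ref{L:radiation}, and it contains the function $\varphi$ of Proposition~\ref{p:trap} because $\E_\infty\le\E(w_0)$. Two disjoint open sets cannot cover a path that meets both, so such a path contains data leading to (iii). The last assertion follows by taking the path $\alpha\varphi$, $0\le\alpha\le1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
The free wave tends to zero in $L^4$, and so does $u_b(t)$ by the Gagliardo--Nirenberg inequality. Suppose that $u(t)-e^{it\Delta}v$ is precompact in $L^2$. Then $e^{-it\Delta}u(t)-v\rightharpoonup0$, so $v=u_+$ and $u_b(t)$ is precompact in $L^2$. As $u_b(t)\rightharpoonup0$, this forces $m=0$, a contradiction.
\end{proof}

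\section{Strichartz estimates and stability of scattering}\label{S:stability}

Because of the resonance, the relevant dispersive estimate is the one-dimensional one. The term $N(w)$ is singular at $r=0$, so we need this estimate at the level of $w'$. We obtain it through a Darboux transformation. In this section all norms are over $\R$.

\begin{proof}[Proof of Proposition~\ref{p:stability}]
Fix $\kappa_1>0$ with $V+\kappa_1^2>0$, and let $\beta$ solve
\[
\beta'=V+\kappa_1^2-\beta^2,\qquad\beta(0)=0.
\]
Then $\beta$ is odd, bounded, and positive for $r>0$. The identity $(\beta-\kappa_1)'=V-(\beta+\kappa_1)(\beta-\kappa_1)$ shows that $\beta-\kappa_1$ and its derivatives decay rapidly as $r\to+\infty$. Setting $D=\partial_r-\beta$ and $H_1=H-2\beta'$, we have
\[
D^*D=H+\kappa_1^2,\qquad DD^*=H_1+\kappa_1^2.
\]
Consequently $DH=H_1D$ and $\|Dw\|_{L^2}\sim\|w\|_{H^1}$.

On odd functions $H$ is nonnegative, so its spectrum there is purely absolutely continuous. The wave operator $\lim_{t\to\infty}e^{itH}e^{it\partial_r^2}$ is unitary on odd $L^2$ functions \cite{RS}, and by the intertwining relation the limit also holds in $H^1$. In particular, $D$ maps odd $H^1$ functions into the absolutely continuous subspace of $H_1$. On that subspace, the estimate
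\[
\|e^{-itH_1}\|_{L^1\to L^\infty}\lesssim|t|^{-1/2}
\]
holds for every real potential that is integrable against $\langle r\rangle^2$, resonant or not \cite{GS}. It implies the Strichartz estimates with the norms $L^\infty_tL^2$ and $L^4_tL^\infty$ and the dual norm $L^{4/3}_tL^1$.

Let $G=Dw$. For $r\ge0$,
\[
w(r)=-\int_r^\infty\exp\Bigl(-\int_r^\rho\beta\Bigr)G(\rho)\,d\rho.
\]
Hence $\|w\|_{W^{1,\infty}}\lesssim\|G\|_{L^\infty}$ and, as $w$ is odd, $|w(r)|\lesssim\|G\|_{L^\infty}\min(|r|,1)$. It follows that $|DN(w)|\lesssim\|G\|_{L^\infty}^3\langle r\rangle^{-2}$. Since $i\partial_tG=H_1G-DN(w)$, we obtain
\[
\|G\|_{L^4([t_0,t_1];L^\infty)}\le\|e^{-i(t-t_0)H_1}G(t_0)\|_{L^4([t_0,\infty);L^\infty)}+C\|G\|_{L^4([t_0,t_1];L^\infty)}^3.
\]
The left side is finite by (L2). By a continuity argument, there is $\eta_0>0$ such that the condition
\begin{equation}\label{criterion}
\|e^{-i(t-t_0)H_1}Dw(t_0)\|_{L^4([t_0,\infty);L^\infty)}<\eta_0\quad\text{for some }t_0
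\end{equation}
implies $G\in L^4([t_0,\infty);L^\infty)$. In that case $e^{itH_1}G(t)$ converges in $L^2$, so $e^{itH}w(t)$ converges in $H^1$. By completeness of the wave operator, $b(t)\to0$ in $H^1$.

Finally, we may write $e^{it\partial_r^2}w_+=e^{-itH}\tilde w_++o_{H^1}(1)$ for some odd $\tilde w_+\in H^1$. The norm in \eqref{criterion} is therefore at most $C\|b(t_0)\|_{H^1}+o(1)$ as $t_0\to\infty$. So \eqref{criterion} holds if $\eta_1$ is small. By (L1), it is an open condition on $w_0$.
\end{proof}

\section{Decay of the bound part}\label{S:decay}

We estimate outgoing waves from the future and incoming waves from the past, as in the method of Enss \cite{Enss} and in \cite{Tao04}. Let $\Pi_\pm$ be the Fourier multipliers on $\R$ with symbols $1-\chi(\pm R\xi)$.

\begin{lemma}\label{L:inout}
For $\tau\ge0$ and $j=0,1,2$,
\[
\bigl\|1_{\{r\ge4R\}}\,\partial_r^je^{\mp i\tau\partial_r^2}\Pi_\pm\,1_{\{r\le3R+\tau/R\}}\bigr\|_{L^2\to L^2}\lesssim R^{-j}(1+\tau/R^2)^{-2}.
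\]
\end{lemma}

\begin{proof}
By scaling and complex conjugation we may take $R=1$ and the upper sign. The convolution kernel is a multiple of $\int e^{i(z\xi+\tau\xi^2)}\xi^j(1-\chi(\xi))\,d\xi$, and only $z\ge1-\tau$ matters. For $\xi\ge1$ the derivative of the phase is at least $z+2\tau\ge1+\tau$. Repeated integration by parts bounds the kernel by $C(z+2\tau)^{-3}$. Now apply Young's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:decay}]
Let $a(R)=\limsup_{t\to\infty}\|b'(t)\|_{L^2(R,\infty)}$, so that $a(R)\lesssim1$. For $R\ge1$, the function $Z=(1-\chi_R)b$ on $\R$ solves
\[
i\partial_tZ+Z''=S_1+S_2,\qquad S_1=-2(\chi_R'b)'+\chi_R''b,\qquad S_2=(1-\chi_R)F.
\]
Free waves with positive frequency eventually leave $(-\infty,2R]$, and $e^{-it\partial_r^2}b(t)\rightharpoonup0$. Hence $e^{-it\partial_r^2}\Pi_+Z(t)\rightharpoonup0$. With $S=S_1+S_2$, and the first integral understood weakly, we therefore have
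\begin{align*}
\Pi_+Z(t)&=i\int_0^\infty e^{-i\tau\partial_r^2}\Pi_+S(t+\tau)\,d\tau,\\
\Pi_-Z(t)&=e^{it\partial_r^2}\Pi_-Z(0)-i\int_0^te^{i\tau\partial_r^2}\Pi_-S(t-\tau)\,d\tau.
\end{align*}
We estimate the derivative of each term in $L^2(4R,\infty)$.

The free term moves to the left, so its contribution tends to zero. The source $S_1$ is supported in $[R,2R]$. By Lemma~\ref{L:inout}, it contributes at most
\[
C\int_0^\infty R^{-3}(1+\tau/R^2)^{-2}\,d\tau\lesssim R^{-1}.
\]

For $S_2$ we use $\|w\|_{L^\infty}^2\lesssim\eps$, which follows from \eqref{sup}. It gives
\[
|S_2'|\lesssim1_{\{r\ge R\}}\,r^{-2}\bigl(\eps|w'|+R^{-1}(|w|+|w'|)\bigr).
\]
Also $r^{-2}e^{it\partial_r^2}w_+'\to0$ in $L^2(1,\infty)$. So for $\rho\ge R$,
\[
\sup_t\|S_2'(t)\|_{L^2(\rho,\infty)}\lesssim\rho^{-2},\qquad\limsup_{t\to\infty}\|S_2'(t)\|_{L^2(\rho,\infty)}\lesssim\rho^{-2}\bigl(\eps a(R)+R^{-1}\bigr).
\]
We split $S_2'(t\pm\tau)$ at $r=3R+\tau/R$. On the left piece we use Lemma~\ref{L:inout} with $j=0$, and on the right piece the $L^2$-boundedness of the propagator. By Fatou's lemma, the upper limit of the contribution of $S_2$ is at most
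\[
C\bigl(\eps a(R)+R^{-1}\bigr)\int_0^\infty\bigl[R^{-2}(1+\tau/R^2)^{-2}+(R+\tau/R)^{-2}\bigr]\,d\tau\lesssim\eps a(R)+R^{-1}.
\]

The remaining frequencies satisfy $\|(1-\Pi_+-\Pi_-)Z'\|_{L^2}\lesssim R^{-1}$. Altogether,
\[
a(4R)\le CR^{-1}+C\eps\,a(R).
\]
If $C\eps\le\frac18$, iteration shows that $Ra(R)$ is bounded.
\end{proof}

\section{Proof of Proposition~\ref{p:key}}\label{S:key}

In this section $w=\psi f$ denotes the solution $U$ of Proposition~\ref{p:key}. We write $\HH(t)=\HH(w(t))$ and $\E=\E(w)$, so that $0\le\E\le\eps^2$. By \eqref{keyhyp}, for $r\ge1$,
\begin{equation}\label{ext}
\|w'(t)\|_{L^2(r,\infty)}+\|f'(t)\|_{L^2(r,\infty)}\lesssim r^{-1},\qquad|w(t,r)|^2\lesssim r^{-1}.
\end{equation}

\subsection{The solution at the parabolic scale}
We first show that no mass is present in the region $r\sim R$, $|t|\lesssim R^2$, as $R\to\infty$. This will remove the boundary terms in the virial identity.

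\begin{lemma}\label{L:parabolic}
For every $\alpha\in(0,1)$,
\[
\lim_{R\to\infty}\ \sup_{|t|\le2R^2}\int_{\alpha R}^{2R}|w(t,r)|^2\,dr=0.
\]
\end{lemma}

\begin{proof}
The functions $w_R(t,r)=R^{1/2}w(R^2t,Rr)$ are bounded in $L^\infty_tL^2$. They satisfy $\|w_R'(t)\|_{L^2(\rho,\infty)}\lesssim\rho^{-1}$ for $\rho\ge1/R$, and
\[
i\partial_tw_R+w_R''=\bigl(R^2V(Rr)-r^{-2}|w(R^2t,Rr)|^2\bigr)w_R.
\]
By \eqref{ext}, the coefficient on the right tends to zero uniformly on $\{r\ge\rho\}$ for each $\rho>0$. By Arzel\`a--Ascoli, every sequence $R\to\infty$ has a subsequence along which $w_R\to Z$ in $C_{\loc}(\R;L^2_{\loc}(0,\infty))$. It suffices to show that $Z=0$.

The limit solves $i\partial_tZ+Z''=0$ for $r>0$. It belongs to $L^\infty_tL^2$ and satisfies $\|Z'(t)\|_{L^2(\rho,\infty)}\lesssim\rho^{-1}$. Since $w(0)\in L^2$, we also have $Z(0)=0$. Therefore, for $\Im\lambda>0$, the function
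\[
\tilde Z(\lambda,r)=\int_0^\infty e^{i\lambda t}Z(t,r)\,dt
\]
is an $L^2$ solution of $\tilde Z''+\lambda\tilde Z=0$. So $\tilde Z=A(\lambda)e^{ir\sqrt\lambda}$, where $A$ is holomorphic and $q=\Im\sqrt\lambda>0$. The bound on $Z'$ gives
\[
|A(\lambda)|^2\,\frac{|\lambda|e^{-2q\rho}}{2q}=\|\tilde Z'\|_{L^2(\rho,\infty)}^2\lesssim(\rho\Im\lambda)^{-2}.
\]
Take $\rho=1/q$. For $\lambda$ near the interval $[1,2]$ we have $q\sim\Im\lambda$, and hence $|A(\lambda)|^2\lesssim\Im\lambda$. Thus $A$ extends continuously by zero to this interval. By the reflection principle $A\equiv0$, so $Z=0$ for $t\ge0$. The same argument applies to $\overline{Z(-t)}$.
\end{proof}

\subsection{Resolvent estimates}
The next bounds are uniform in the spectral parameter, including near the resonance.

\begin{lemma}\label{L:ODE}
Let $\lambda\in\R\setminus\{0\}$. Let $W=\psi v\in H^1_0(0,\infty)$ vanish for large $r$ and solve $(H-\lambda)W=F\in L^1$. Then for $r\ge1$,
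\begin{gather}
|\lambda|^{1/2}\|W\|_{L^\infty}\lesssim\|F\|_{L^1},\label{ode1}\\
\int_0^r\psi^2|v'|^2\lesssim r\|F\|_{L^1}^2,\label{ode2}\\
\bigl|v'(r)+|\lambda|^{1/2}v(r)\bigr|\lesssim\int_r^\infty|F|+r^{-1}\|F\|_{L^1}.\label{ode3}
\end{gather}
\end{lemma}

\begin{proof}
Put $k=|\lambda|^{1/2}$. If $\lambda<0$, then by \eqref{sup},
\[
k\|W\|_{L^\infty}^2\lesssim\HH(W)+k^2\M(W)\le\|F\|_{L^1}\|W\|_{L^\infty}.
\]
If $\lambda>0$, we use the Jost solutions $e_\pm\sim e^{\pm ikr}$ of $(H-\lambda)e=0$. They are bounded on $r\ge0$ uniformly in $k$ \cite{DT}, and their Wronskian has modulus $2k$. Variation of constants from $r=\infty$ gives $|W(r)|\lesssim k^{-1}\int_r^\infty|F|$. This proves \eqref{ode1}.

For \eqref{ode2}, write the equation as $-(\psi^2v')'=\psi(F+\lambda W)$. If $kr\le1$, integrate from $0$. For $\rho\le r$ this gives
\[
|\psi v'(\rho)|\lesssim\|F\|_{L^1}+k^2r\|W\|_{L^\infty}\lesssim\|F\|_{L^1}.
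\]
If $kr\ge1$, multiply the equation by $\chi_r^2\bar v$ and integrate by parts:
\[
\int\chi_r^2\psi^2|v'|^2\lesssim(k^2r+r^{-1})\|W\|_{L^\infty}^2+\|F\|_{L^1}\|W\|_{L^\infty}\lesssim r\|F\|_{L^1}^2.
\]

For \eqref{ode3}, write the equation as $v''+\lambda v=-\tilde F$, with $\tilde F=(F+2\psi'v')/\psi$. Then
\[
v'(r)+kv(r)=\int_r^\infty\Gamma\bigl(k(\rho-r)\bigr)\tilde F(\rho)\,d\rho,
\]
where $\Gamma(z)=e^{-z}$ if $\lambda<0$ and $\Gamma(z)=\cos z-\sin z$ if $\lambda>0$. In both cases $|\Gamma|\le2$. Finally, \eqref{ode2} and the rapid decay of $\psi'$ give $\int_r^\infty|\psi'v'|\lesssim r^{-1}\|F\|_{L^1}$.
\end{proof}

We apply this to a localized piece of $w$. Fix $\delta\in(0,1)$, let $s$ be large, and set
\[
R=(s/\delta)^{1/2},\qquad\eta(t)=\chi(|t|/s),\qquad h(t,r)=\eta(t)f(t,r).
\]
Below, $o(1)$ refers to the limit $s\to\infty$ with $\delta$ and $\eps$ fixed. The quantity we want to control is
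\[
Y(s)=\int_{-s}^s\HH(t)^{3/2}\,dt.
\]
We abbreviate $y=Y(2s)^{1/2}$ and $\sigma=(R/s)^{1/2}$. Note that $\sigma\log R=o(1)$.

\begin{lemma}\label{L:local}
We have
\begin{align}
\|\psi(r)h(\cdot,r)\|_{\dot H^{1/2}_t}&\lesssim y+\sigma&&(0<r\le R),\label{loc1}\\
\int_\R\int_0^r\psi^2|h'|^2\,d\rho\,dt&\lesssim r(y+\sigma)^2&&(1\le r\le R),\label{loc2}\\
\bigl\|h'(\cdot,r)+|\partial_t|^{1/2}h(\cdot,r)\bigr\|_{L^2_t}&\lesssim r^{-1}y+\sigma&&(1\le r\le R).\label{loc3}
\end{align}
\end{lemma}

\begin{proof}
The function $W=\eta\chi_Rw$ equals $\psi h$ for $r\le R$. It solves $(H-i\partial_t)W=F_1+F_2$, where
\[
F_1=\eta\chi_RN(w),\qquad F_2=-i\eta'\chi_Rw-\eta(2\chi_R'w'+\chi_R''w).
\]
By \eqref{pw2}, $\|F_1(\cdot,r)\|_{L^2_t}\lesssim y\min(r^{-1/2},r^{-2})$. The term $F_2$ is supported in $|t|\le2s$, $r\le2R$. By \eqref{ext}, $\|F_2(t)\|_{L^2}\lesssim s^{-1}+R^{-2}\lesssim s^{-1}$. Hence $\int\|F_2(\cdot,r)\|_{L^2_t}\,dr\lesssim\sigma$, and for all $r\ge0$,
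\[
\int_r^\infty\|(F_1+F_2)(\cdot,\rho)\|_{L^2_t}\,d\rho\lesssim\frac y{1+r}+\sigma.
\]
Now take the Fourier transform in $t$ and apply Lemma~\ref{L:ODE} for almost every $\lambda$. Plancherel's theorem and Minkowski's inequality give the three estimates.
\end{proof}

The favorable sign in the virial identity comes from the next lemma. It says that the time integral of $|f|^4$ is essentially decreasing in $r$. Define
\[
p(r)=\int_\R|h(t,r)|^4\,dt,\qquad X=\int_\R\eta^4|f(t,1)|^6\,dt.
\]

\begin{lemma}\label{L:mono}
For almost every $r\in[1,R]$,
\begin{equation}\label{mono1}
p'(r)\le Cy(r^{-1}y+\sigma).
\end{equation}
If $1\le R_0\le R$, then for almost every $r\in[1,R_0]$,
\begin{equation}\label{mono2}
p'(r)\le-cX+C_{R_0}\bigl(\eps^{1/2}y^2+\sigma y+\sigma^2\bigr),
\end{equation}
where $c>0$ does not depend on $R_0$.
\end{lemma}

\begin{proof}
Let $g(z)=|z|^2z$, so that $p'(r)=4\Re\int\overline{g(h)}\,h'\,dt$. By \eqref{pw1}, for $r\ge1$,
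\[
\|g(h(\cdot,r))\|_{L^2_t}\lesssim y,\qquad\|h(\cdot,r)\|_{L^\infty_t}^2\lesssim\eps.
\]
Since $g$ is the gradient of a convex function, we have the Stroock--Varopoulos type inequality
\[
\Re\int\overline{g(h)}\,|\partial_t|^{1/2}h\,dt=c\iint\frac{\Re\bigl[\overline{(g(h(t))-g(h(t')))}\,(h(t)-h(t'))\bigr]}{|t-t'|^{3/2}}\,dt\,dt'\ge0.
\]
Together with \eqref{loc3}, this proves \eqref{mono1}.

For \eqref{mono2}, multiply \eqref{feq} by $\eta$ and integrate from $0$ to $r$:
\[
\psi^2h'(r)=-\eta\int_0^r\nu g(f)\,d\rho-i\int_0^r\psi^2\partial_th\,d\rho+i\eta'\int_0^r\psi^2f\,d\rho.
\]
We pair each term on the right with $4g(h(\cdot,r))$ in time and take the real part. In the error terms, constants may depend on $R_0$.

By \eqref{pw1}, $|g(f(t,\rho))-g(f(t,1))|\lesssim_{R_0}\HH(t)\rho^{-3/2}$ for $\rho\le R_0$. Also $\HH^{7/4}\le\eps^{1/2}\HH^{3/2}$. So the first term contributes
\[
-4X\int_0^r\nu+O_{R_0}(\eps^{1/2}y^2).
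\]
The Gagliardo formula for the $\dot H^{1/2}$-norm gives $\|g(h(\cdot,r))\|_{\dot H^{1/2}_t}\lesssim\eps\|h(\cdot,r)\|_{\dot H^{1/2}_t}$. By \eqref{loc1}, the second term therefore contributes $O_{R_0}(\eps(y+\sigma)^2)$. The third contributes $O_{R_0}(s^{-1/2}y)$, and $s^{-1/2}\le\sigma$. Since $\psi(r)\sim1$ and $\int_0^r\nu\gtrsim1$ for $r\ge1$, we obtain \eqref{mono2}.
\end{proof}

\subsection{The virial identity}
We choose the virial weight so that the resonance makes no contribution to the linear terms. Let
\[
\Psi(r)=\int_0^r\psi^2,\qquad\zeta(r)=\chi_R(r)\int_0^r\frac{\Psi}{\psi^2},\qquad\Phi=\psi^2\zeta',\qquad I(t)=\int\zeta|w|^2.
\]
The weight $\zeta(|x|)$ is smooth and compactly supported on $\R^3$, and $0\le\zeta\lesssim r^2$. We have $\Phi=\Psi$ on $[0,R]$, and $|\Phi^{(j)}|\lesssim R^{1-j}$ on $[R,\infty)$.

From \eqref{feq} we get $I'=2\Im\int\Phi\bar ff'$. Differentiating again and integrating by parts,
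\begin{align*}
\tfrac12I''={}&-\Im\int\partial_tf\,(2\Phi\bar f'+\Phi'\bar f)\\
={}&\ 2\int\Bigl(\Phi'-\frac{2\Phi\psi'}\psi\Bigr)|f'|^2+\int\psi^2\Bigl(\frac{\Phi'}{\psi^2}\Bigr)'\Re(\bar ff')\\
&-\int\frac{\psi^2}{r^2}\Bigl(\Phi'|f|^4+\tfrac12\Phi\,(|f|^4)'\Bigr).
\end{align*}
This is the usual localized virial identity written in terms of $f$, and it holds for $H^1$ solutions by the usual approximation argument. On $[0,R]$ we have $\Phi'=\psi^2$, so the second integrand vanishes there. By \eqref{ext}, all contributions from $r\ge R$ are $O(R^{-2})$. Since $2\HH-\G=4\E$, we arrive at
\begin{equation}\label{virial}
\tfrac12I''=4\E-4\int_0^R\frac{\Psi\psi'}\psi|f'|^2-\frac12\int_0^R\omega\,(|f|^4)'+O(R^{-2}),\qquad\omega=\frac{\psi^2\Psi}{r^2}.
\end{equation}
The coefficients satisfy
\[
\Bigl|\frac{\Psi\psi'}\psi\Bigr|\lesssim\psi^2\langle r\rangle^{-2},\qquad\omega\sim\min(r^3,r^{-1}).
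\]
The slow decay of $\omega$ is the source of the logarithm.

\subsection{Completion of the proof}
We multiply \eqref{virial} by $\eta^4$ and integrate in time. Let $R_0\ge2$ be a constant to be chosen, and take $s$ so large that $R\ge R_0$. The constants $c$ and $C$ below do not depend on $R_0$, $\eps$, $\delta$ or $s$.

\emph{The left side.} For each $\alpha\in(0,1)$,
\[
I(t)\lesssim\alpha^2R^2+R^2\int_{\alpha R}^{2R}|w|^2.
\]
By Lemma~\ref{L:parabolic}, $\sup_{|t|\le2s}I(t)=o(R^2)$. Hence
\[
\Bigl|\int\eta^4I''\,dt\Bigr|=\Bigl|\int(\eta^4)''I\,dt\Bigr|\lesssim s^{-1}\sup_{|t|\le2s}I(t)=o(1).
\]

\emph{The error terms.} The last term in \eqref{virial} contributes $O(s/R^2)=O(\delta)$. Summing \eqref{loc2} over dyadic values of $r$ shows that the term containing $|f'|^2$ contributes $O(y^2+\sigma^2)$.

\emph{The quartic term.} It contributes $-\frac12\int_0^R\omega p'\,dr$. For $r\le1$, \eqref{pw1} gives $\omega|(|f|^4)'|\lesssim\HH^{3/4}\psi|f'|$. By \eqref{loc2}, this range contributes $O(y^2+\sigma^2)$. On $[1,R_0]$ we use \eqref{mono2}. On $[R_0,R]$ we use \eqref{mono1}, which gives
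\[
\int_{R_0}^R\omega p'\,dr\le Cy^2+Cy\sigma\log R.
\]
Since $y\sigma\log R\le\eps y^2+o(1)$, we find that
\[
-\int_0^R\omega p'\,dr\ge c(\log R_0)X-\bigl(C+C_{R_0}\eps^{1/2}\bigr)y^2-o(1).
\]

Collecting these estimates, we obtain
\begin{equation}\label{main}
4\E\int\eta^4\,dt+c(\log R_0)X\le\bigl(C+C_{R_0}\eps^{1/2}\bigr)Y(2s)+C\delta+o(1).
\end{equation}
We now use the hypothesis $\E\ge0$. By \eqref{pw3} and $\E\le\eps^2$, we have $\HH(t)^{3/2}\lesssim|f(t,1)|^6+\eps\E$. Therefore
\[
Y(s)\lesssim X+\eps\,\E\int\eta^4\,dt.
\]
If $\eps\log R_0\le1$ and $C_{R_0}\eps^{1/2}\le1$, then \eqref{main} implies
\[
(\log R_0)\,Y(s)\le C_1Y(2s)+C\delta+o(1),
\]
with $C_1$ depending only on $V$. We fix $R_0$ so that $\log R_0\ge4C_1$, and then take $\eps$ small enough for the two conditions above. The function $Y$ does not depend on $\delta$, and $\delta$ was arbitrary. It follows that
\[
Y(s)\le\tfrac14Y(2s)+e(s),\qtq{where}0\le e(s)\to0\qtq{as}s\to\infty.
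\]
We iterate this inequality and use the trivial bound $Y(s)\le2\eps^3s$:
\[
Y(s)\le\lim_{J\to\infty}4^{-J}Y(2^Js)+\tfrac43\sup_{s'\ge s}e(s')=\tfrac43\sup_{s'\ge s}e(s').
\]
Thus the nondecreasing function $Y$ tends to zero at infinity, so it vanishes identically. Hence $\HH(t)\equiv0$, and \eqref{sup} gives $w\equiv0$. This proves Proposition~\ref{p:key} and completes the proof of Theorem~\ref{T}.\qed

\end{document}
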